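# The universality principle for extreme eigenvalues of sample covariance matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the limiting behaviour of the extreme eigenvalues of sample covariance matrices, and of general sums of i.i.d. low-rank matrices, without assuming that quadratic forms concentrate. Besides the norm of an observation, only its one-dimensional projections are restricted. In particular, the Bai–Yin limits hold for every isotropic vector with a concentrated norm whose projections have bounded moments of some order $q>4$. We also show that random subframes of incoherent tight frames have the MANOVA spectral edges. This gives the limit conjectured by Tropp for the norm of a random submatrix of the Fourier matrix.

## 1. Introduction

Principal components, condition numbers and the error of covariance estimation are governed by the extreme eigenvalues of the sample covariance matrix
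$$\widehat\Sigma=\frac1n\sum_{i=1}^n x_ix_i^*,$$
where $x_1,\dots,x_n$ are independent copies of a vector $x$ of dimension $p$. We are mainly interested in $p$ comparable to $n$. Yaskov [Y] proved that the empirical spectral distribution of $\widehat\Sigma$ is asymptotically the same as for conditionally Gaussian observations once the quadratic forms of $x$ obey a weak law of large numbers. Such a theorem says nothing about individual eigenvalues. The known results on the extreme ones are of three kinds.

Exact limits were found for i.i.d. coordinates in [YBK, BY]. Chafaï and Tikhomirov [CT] extended them to dependent coordinates under tail bounds for the norms of projections of all ranks. The recent local laws [FMPW, MM] and the Tracy–Widom theorem [CL] are much finer, but they require optimal concentration of all quadratic forms.

Results that use only the norm and the one-dimensional projections of $x$ give the right order of magnitude, with unspecified constants. See Tikhomirov [Ti] and Abdalla and Zhivotovskiy [AZ].

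The matrix concentration inequalities of Bandeira, Boedihardjo and van Handel [BBH] and of Brailovskaya and van Handel [BH] have sharp leading terms, given by free probability. They concern Gaussian matrices and sums of matrices of small norm. For the summands $x_ix_i^*/n$ with $x$ isotropic, smallness means $n/p\to\infty$.

This paper makes two contributions. First, we identify the limit law of the largest eigenvalue of a sum of i.i.d. low-rank matrices that need not be small. No law of large numbers for quadratic forms is assumed, and it fails in several of our examples. As a consequence, for vectors with a concentrated norm, the moment condition of [Ti] already yields the exact Gaussian constants.

Second, we treat sampling without replacement from a tight frame. Haikin, Zamir and Gavish [HZG] observed numerically that random subframes of structured frames have MANOVA spectra. Convergence of the spectral distribution is due to Farrell [F] for the Fourier matrix and to Kunisky [K] for incoherent frames. The edges are the subject of a conjecture of Tropp [Tr1] and a question in [K], and we know of no earlier proof for them.

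Our proofs start from the barrier method of Batson, Spielman and Srivastava [BSS], in the random form used in [SV, CT]. As in the method of characteristics (see [SW]), we move the barrier so that the resolvent becomes a supermartingale. Two steps are different. We freeze the next observation and obtain concentration from the randomness of the previous ones. We also cap the resolvent at a logarithmic level, and bound the total effect of capping by the matrix Freedman inequality, whose logarithmic loss is then harmless.

Sections 2 and 3 state the limit theorems. Section 4 contains the underlying non-asymptotic inequality. The proofs are in Section 5 and the Appendix.

## 2. Universality of extreme eigenvalues: independent observations

Vectors are complex, which includes the real case. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the spectral norm and $\preceq$ for the order on Hermitian matrices. Scalars are identified with multiples of the identity.

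Let $Z,Z_1,\dots,Z_n$ be i.i.d. Hermitian $p\times p$ matrices, let $A$ be a deterministic Hermitian matrix, and put
$$S=A+Z_1+\dots+Z_n .$$
The basic case is $Z=\pm xx^*/n$. Consider the following assumptions, where $\theta\ge n^{-1/2}$ and $0\le\chi\le1$.

**(A1)** $\operatorname{rank}Z\le r$ and $\|Z\|\le1$ a.s., and $\|\mathbb EZ^2\|\le1/n$.

**(A2)** For all deterministic unit vectors $u,v$,
$$\mathbb E|u^*Zv|^2\le\theta^2/n\qquad\text{and}\qquad\mathbb P(|Zu|>\theta)\le\chi/n^2 .$$

The bounds in (A1) only fix the scale. For small $\theta$, (A2) says that $Z$ is small on each fixed vector, although $\|Z\|$ may be of order one.

Call $M\succ0$ *admissible* if $M^{-1}-Z\succeq c$ a.s. for some constant $c>0$. Define
$$\Phi_Z(M)=Z(I-MZ)^{-1}=Z+Z(M^{-1}-Z)^{-1}Z,$$
$$\Lambda(Z)=\inf_{M\text{ admissible}}\lambda_{\max}\big(A+M^{-1}+n\,\mathbb E\,\Phi_Z(M)\big).$$
For $Z=\pm xx^*/n$ we have $n\Phi_Z(M)=\pm xx^*/(1\mp x^*Mx/n)$. For $\nu>0$, let
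$$\Lambda_\nu=\inf\{\Lambda(Z1_\Omega):\ \Omega\in\sigma(Z),\ \mathbb P(\Omega^c)\le\nu/n\}.$$

**Theorem 2.1.** *Let $p,A,Z,\theta,\chi$ depend on $n$, and let (A1) and (A2) hold with $r$ fixed. Suppose that $\theta\log^2(np)\to0$, $\chi\to0$ and $\|A\|+n\|\mathbb EZ\|=O(1)$. Then, for all $\nu,\varepsilon>0$,*
$$\liminf_{n\to\infty}\mathbb P\big(\lambda_{\max}(S)\le\Lambda_\nu+\varepsilon\big)\ \ge\ e^{-\nu}\ \ge\ \limsup_{n\to\infty}\mathbb P\big(\lambda_{\max}(S)\le\Lambda_\nu-\varepsilon\big).$$

**Remark 1.** Thus the deterministic numbers $\Lambda_\nu$ are the asymptotic quantiles of $\lambda_{\max}(S)$. Their dependence on $\nu$ accounts for outliers created by single rare observations. If they have a common limit, then $\lambda_{\max}(S)$ converges to it in probability. The smallest eigenvalue is covered by changing signs. The formula for $\Lambda$ is the compound Poisson counterpart of Lehner's formula [L] for free semicircular operators.

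Now let $\Sigma=\mathbb Exx^*$. We introduce two assumptions on $x$.

**(A3)** $n\,\mathbb P(|x|^2>\gamma_nn)\to0$ for some sequence $\gamma_n\to\gamma\in(0,\infty)$.

**(A4)** For some $q>4$ and $c>0$, and all large $n$,
$$\sup_{|u|=1}\mathbb E|u^*x|^q\le n^{q/2-2-c}.$$

Assumption (A4) holds if the moments of some order $q>4$ are bounded, but it also lets them grow polynomially.

**Theorem 2.2.** *Let (A3) and (A4) hold, $\Sigma\preceq I$ and $\log p\le n^{o(1)}$. For each $\varepsilon>0$, with probability tending to one,*
$$(1-\sqrt\gamma)_+^2-1-\varepsilon\ \preceq\ \widehat\Sigma-\Sigma\ \preceq\ 2\sqrt\gamma+\gamma+\varepsilon .$$
*If, in addition, $\Sigma=I$ and $p/n\to\gamma$, then in probability*
$$\lambda_{\max}(\widehat\Sigma)\to(1+\sqrt\gamma)^2,\qquad\lambda_{\min}(\widehat\Sigma)\to(1-\sqrt\gamma)_+^2 .$$

In the following examples $p/n\to\gamma$.

**Example 1.** The Bai–Yin limits hold for every isotropic $x$ with $|x|^2=p$ and $\sup_{|u|=1}\mathbb E|u^*x|^q=O(1)$ for some $q>4$. For instance, choose one of two complementary subspaces of dimension $p/2$ at random, and let $x$ be uniform on its sphere of radius $\sqrt p$. The quadratic form of the projection onto one of these subspaces takes the values $0$ and $p$, so the weak law of [Y] fails.

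**Example 2.** Let $x=y_1\otimes\dots\otimes y_k$, where the $y_j$ are independent and uniform on the sphere of radius $\sqrt d$ in $\mathbb C^d$, $d\ge2$. Then $x$ is isotropic and $|x|^2=p=d^k$. For a unit vector $u\in\mathbb C^d$,
$$\mathbb E|u^*y_1|^{14}=d^7\Big/\binom{d+6}7\le d^4 .$$
Minkowski's inequality and induction on $k$ give $\mathbb E|u^*x|^{14}\le p^4$ for all unit $u\in\mathbb C^p$. So (A4) holds, and random product states have the Bai–Yin edges however $d^k$ tends to infinity. The largest eigenvalue for fixed $k$ and $d\to\infty$ was found in [AHH]. For fixed $d$, the weak law for quadratic forms again fails.

## 3. Universality of extreme eigenvalues: sampling without replacement

Let $\Pi$ be a deterministic orthogonal projection in $\mathbb C^N$ satisfying the following assumption.

**(B)** There are $c\in(0,1]$ and $\alpha_N\to\alpha\in(0,1)$ such that $\max_{j,l}|\Pi_{jl}-\alpha_N1_{j=l}|\le N^{-c}$.

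Let $J\subset\{1,\dots,N\}$ contain each index independently with probability $\beta\in(0,1)$, and let $\Pi_J$ be the corresponding principal submatrix. Put
$$\rho_\pm=\Big(\sqrt{\alpha(1-\beta)}\pm\sqrt{\beta(1-\alpha)}\Big)^2 .$$

**Theorem 3.1.** *Let (B) hold and $N\to\infty$. If $\alpha+\beta<1$, then $\lambda_{\max}(\Pi_J)\to\rho_+$ in probability. If $\beta<\alpha$, then $\lambda_{\min}(\Pi_J)\to\rho_-$ in probability.*

**Remark 2.** Both eigenvalues are monotone in $J$, so the theorem also holds for a uniformly chosen subset of size $(\beta+o(1))N$. The Gram matrix of a unit-norm tight frame of $N$ vectors in $\mathbb C^p$ is $(N/p)\Pi$, with $\alpha_N=p/N$. Hence the theorem covers all such frames with $p/N\to\alpha$ and polynomially small coherence, including equiangular ones. This setting is not contained in Section 2, because a vector drawn from the frame hits a given direction with probability of order $1/n$.

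**Corollary 3.2.** *Let $U$ be an $N\times N$ unitary matrix with $\max|U_{jl}|\le N^{-c}$, $c>0$. Keep each row with probability $\alpha$ and each column with probability $\beta$, all independently. If $\alpha+\beta<1$, the norm of the resulting submatrix tends to $\sqrt{\rho_+}$ in probability.*

For the Fourier matrix and $\alpha=\beta<1/2$, the limit is $2\sqrt{\alpha(1-\alpha)}$, as conjectured in [Tr1].

## 4. A tail inequality for sums of low-rank matrices

**Theorem 4.1.** *Let (A1) and (A2) hold. If $0<\varepsilon<1$, $t\ge1$ and $r\theta t^2\le10^{-4}\varepsilon^{10}$, then*
$$\mathbb P\big(\lambda_{\max}(S)>\Lambda(Z)+80\varepsilon\big)\le pe^{-t}+\frac{2r}\varepsilon\,(\chi+ne^{-t}).$$

**Remark 3.** Suppose $Z\preceq L$ a.s. with $L\ge0$, and let $\sigma^2=\|n\mathbb EZ^2\|$. For $1/m>L$ we have $\Phi_Z(mI)\preceq Z+Z^2/(1/m-L)$. Optimizing over $m$ gives
$$\Lambda(Z)\le\lambda_{\max}(\mathbb ES)+2\sigma+L .\tag{1}$$
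In the matrix Bernstein inequality, $\sigma$ and $L$ are multiplied by $\sqrt{\log p}$ and $\log p$. Here logarithms multiply only the weak parameter $\theta$. The constants and exponents in the condition on $\theta$ have not been optimized.

## 5. Proofs

Assumptions (A1) and (A2) give, for each unit vector $u$,
$$\mathbb E|Zu|^4\le\theta^2\,\mathbb E|Zu|^2+\chi/n^2\le2\theta^2/n.\tag{2}$$

Let $F$ be the range of $Z$, and write $B_F$ for the compression of a matrix $B$ to $F$. The Schur complement of $R^{-1}$ onto $F$ is $(R_F)^{-1}$, and subtracting $Z$ changes only the $F$-block. Hence
$$\big[(R^{-1}-Z)^{-1}\big]_F=\big((R_F)^{-1}-Z_F\big)^{-1}.\tag{3}$$
This holds if $R$ has a definite imaginary part, and also if $R\succ0$ and $R^{-1}\succ Z$. For $R\succ0$, the condition $R^{-1}\succ Z$ is equivalent to $(R_F)^{-1}\succ Z_F$.

We use the matrix Freedman inequality [Tr2] in the following form, where $\mathbb E_{k-1}$ is the conditional expectation given the past. All lemmas are proved in the Appendix.

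**Lemma 5.1.** *Let $Y_k$ be adapted, square integrable Hermitian $d\times d$ matrices, and let $B,t>0$. Outside an event of probability $de^{-t}$,*
$$\sum_{k\le m}(Y_k-\mathbb E_{k-1}Y_k)\preceq B^{-1}\sum_{k\le m}\mathbb E_{k-1}Y_k^2+tB$$
*for every $m$ such that $Y_1,\dots,Y_m\preceq B$.*

**Proof of Theorem 2.1.** Choose $\Omega$ that nearly attains $\Lambda_\nu$. The matrices $Z_i1_{\Omega_i}$ satisfy (A1) and (A2), and they all coincide with the $Z_i$ with probability at least $(1-\nu/n)^n$. Theorem 4.1, whose proof below does not use the present theorem, gives the first inequality on taking $t=2\log(np)$.

Suppose the second inequality fails. Then there is $\varepsilon>0$ such that, along a subsequence, with $\lambda=\Lambda_\nu-\varepsilon$, the event
$$\mathcal E=\{\lambda-S\succeq\varepsilon\}$$
has probability at least $\delta>e^{-\nu}$. We will show that $\Lambda_\nu\le\lambda+o(1)$, which is a contradiction. Implied constants do not depend on $n$ or on the unit vectors $u,v$.

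The variable $u^*Su$ has bounded mean and variance, so $\mathbb E(u^*Su\mid\mathcal E)=O(1)$. Together with (1), this shows that $\lambda=O(1)$. Put
$$M=\mathbb E\big[(\lambda-S)^{-1}\mid\mathcal E\big].$$
Then $M\preceq1/\varepsilon$. Jensen's inequality gives $u^*Mu\ge1/(\lambda-\mathbb E(u^*Su\mid\mathcal E))$, so $\|M^{-1}\|=O(1)$.

*Step 1: concentration of the resolvent.* Let $\eta=\theta^{1/10}$ and $z=\lambda+\mathrm i\eta$. Set
$$R=(z-S)^{-1},\qquad R_i=(z-S+Z_i)^{-1},\qquad\bar R=\mathbb ER_1 .$$
We have $R-R_i=R_i(Z_i+Z_iRZ_i)R_i$, and $R_i$ is independent of $Z_i$. By (A2) and (2),
$$\mathbb E|u^*(R-R_i)v|^2=O(\eta^{-6}\theta^2/n)=O(\eta^{14}/n).$$
By the Efron–Stein inequality, $u^*Rv$ has variance $O(\eta^{14})$, and hence so does $u^*R_1v$.

On $\mathcal E$ we have $R=(\lambda-S)^{-1}+O(\eta)$. Since $\mathbb P(\mathcal E)\ge\delta$, it follows that
$$\mathbb ER=M+O(\eta),\qquad\bar R=M+O(\eta)$$
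in norm. As $M$ is Hermitian,
$$\mathbb E|R_1v|^2=|\operatorname{Im}v^*\bar Rv|/\eta=O(1).\tag{4}$$

Let $F_i$ be the range of $Z_i$, and define
$$\mathcal B_i=\{\|(R_i-\bar R)_{F_i}\|>\eta\},\qquad H_i=(M_{F_i})^{-1}-(Z_i)_{F_i}.$$
Since $\dim F_i\le r$, Chebyshev's inequality gives $\mathbb P(\mathcal B_i\mid Z_i)=O(\eta^{12})$. The matrices $H_i$ are bounded, and (3) gives
$$(R_{F_i})^{-1}=H_i+O(\eta)\quad\text{outside }\mathcal B_i.\tag{5}$$

*Step 2: the exceptional event.* Let $\Omega_i=\{H_i\succeq\varepsilon/2\}\in\sigma(Z_i)$ and $\nu_n=n\mathbb P(\Omega_1^c)$. On $\mathcal E$ we have $R_{F_i}=X+O(\eta)$ with $0\prec X\preceq1/\varepsilon$. So on $\mathcal E\setminus\mathcal B_i$, (5) gives $XH_i=I+O(\eta)$, whence
$$H_i=X^{-1}+O(\eta)\succeq\varepsilon/2 .$$
Thus $\mathcal E\cap\Omega_i^c\subset\mathcal B_i$ for large $n$. The binomial variable $\mathcal N=\sum_i1_{\Omega_i^c}$ therefore satisfies $\mathbb E[\mathcal N1_{\mathcal E}]=O(\eta^{12}\nu_n)$.

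If $\nu_n\to\infty$ along a subsequence, then $\mathcal N/\nu_n\to1$ in probability, which contradicts $\mathbb P(\mathcal E)\ge\delta$. So $\nu_n$ is bounded, and
$$\delta\le\mathbb P(\mathcal N=0)+o(1)\le e^{-\nu_n}+o(1).$$
Hence $\nu_n\le\nu$ for large $n$. By (3), $M$ is admissible for $Z_11_{\Omega_1}$.

*Step 3: an equation for $M$.* Taking expectations in $(z-S)R=I$ gives
$$I=(z-A)\mathbb ER-n(\mathbb EZ)\bar R-n\mathbb E[Z_1R_{F_1}Z_1R_1].$$
We claim that replacing $R_{F_1}$ by $1_{\Omega_1}H_1^{-1}$ changes the last term by $o(1)$ in norm. Suppose the difference $W$ of these two matrices has norm at most $b$ on an event $\mathcal C$. By the Cauchy–Schwarz inequality, (A1) and (4),
$$n\mathbb E\big[1_{\mathcal C}|u^*Z_1WZ_1R_1v|\big]\le O(b)\,\big(n\mathbb E[1_{\mathcal C}|Z_1u|^2]\big)^{1/2}.$$
We apply this to three events.

- On $\Omega_1\setminus\mathcal B_1$, (5) gives $b=O(\eta)$, and the last factor is at most $1$.
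- On $\Omega_1\cap\mathcal B_1$, $b=O(1/\eta)$, and the last factor is $O(\eta^6)$.
- On $\Omega_1^c$, $b=1/\eta$, and by (2) the last factor is at most $(2\theta^2\nu)^{1/4}=O(\eta^5)$.

This proves the claim. By (3), $Z_1H_1^{-1}Z_1=\Phi_{Z_1}(M)-Z_1$ on $\Omega_1$. By (A2), $\|n\mathbb E[Z_11_{\Omega_1^c}]\|\le\theta\sqrt\nu$. Using the independence of $Z_1$ and $R_1$, we obtain
$$I=\big(\lambda-A-n\mathbb E[1_{\Omega_1}\Phi_{Z_1}(M)]\big)M+o(1).$$
Multiplying by $M^{-1}$ shows that $\Lambda(Z_11_{\Omega_1})\le\lambda+o(1)$. Q.e.d.

**Proof of Theorem 2.2.** We may take $c\le1$. By (A4) and Hölder's inequality, for any event $\mathcal C$ of probability $O(1/n)$,
$$\|\mathbb E[xx^*1_{\mathcal C}]\|=O(n^{-(2+2c)/q})=o(1).\tag{6}$$
By (A3), we may therefore replace $x$ by $x1(|x|^2\le\gamma_nn)$. This changes $\Sigma$ by $o(1)$ and, with probability tending to one, does not change the sample.

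Let $Z=\pm xx^*/n$. For large $n$, the matrix $\tilde Z=Z/(1+\gamma)$ satisfies (A1), and $|\tilde Zu|\le|u^*x|/\sqrt n$. Put $\theta=n^{-c/(2q)}$. Markov's inequality gives $\mathbb P(|\tilde Zu|>\theta)\le n^{-2-c/2}$. Moreover,
$$\mathbb E|u^*x|^4\le\frac{\theta^2n}4+\Big(\frac{\theta\sqrt n}2\Big)^{4-q}\mathbb E|u^*x|^q\le\theta^2n$$
for large $n$. So $\tilde Z$ satisfies (A2) with $\chi=n^{-c/2}$. Since $\Lambda$ is homogeneous in $(A,Z)$, Theorems 2.1 and 4.1 apply to $Z$.

Take $A=\mp\Sigma$ and $M=mI$, with $m\gamma<1$ in the case of the upper sign. Then
$$\Lambda(Z)\le\frac1m+\frac{m\gamma}{1\mp m\gamma}+o(1).$$
The infimum over $m$ is $2\sqrt\gamma+\gamma$ for the upper sign and $1-(1-\sqrt\gamma)_+^2$ for the lower sign. Theorem 4.1 gives the first assertion.

For the second assertion take $A=0$. Let $\mathbb P(\Omega^c)\le\nu/n$ and $y=x1_\Omega$. By (6), $\mathbb Eyy^*=I+o(1)$, uniformly in $\Omega$. For $M$ admissible for $Z1_\Omega$, put $s=y^*My/n$ and $a=\mathbb Es$, so that $\operatorname{tr}M=na(1+o(1))$.

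We use the bound $\lambda_{\max}(B)\ge\operatorname{tr}(MB)/\operatorname{tr}M$. The function $s\mapsto\pm s/(1\mp s)$ is convex for both signs, so
$$\lambda_{\max}\Big(M^{-1}\pm\mathbb E\frac{yy^*}{1\mp s}\Big)\ge\frac1{\operatorname{tr}M}\Big(p\pm n\mathbb E\frac s{1\mp s}\Big)\ge(1+o(1))\Big(\frac p{na}\pm\frac1{1\mp a}\Big).$$
Minimize over $a\in(0,1)$ for the upper sign and over $a>0$ for the lower sign. This gives, respectively,
$$\Lambda_\nu\ge(1+\sqrt\gamma)^2-o(1),\qquad\Lambda_\nu\ge-(1-\sqrt\gamma)_+^2-o(1).$$
As $\nu$ is arbitrary, Theorem 2.1 supplies the matching bounds. Q.e.d.

**Proof of Theorem 3.1.** The second assertion follows from the first, applied to $I-\Pi$. Let $x_j=\Pi e_j$, regarded as vectors in the range of $\Pi$. Then $x_j^*x_l=\Pi_{jl}$ and $\sum_jx_jx_j^*=I$. With $\delta_j=1(j\in J)$, we must find the limit of
$$\lambda_{\max}(\Pi_J)=\lambda_{\max}\Big(\sum_j\delta_jx_jx_j^*\Big).$$

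*Step 1: a family of measures.* For a real random variable $V$ with $|V|\le C_0$, put
$$g_V(w)=\mathbb E(w-V)^{-1},\qquad\zeta_V(w)=w-\frac{1-\alpha_N}{g_V(w)}.$$
Let $\omega$ be the inverse of $\zeta_V$ near infinity. Up to scaling, it is the subordination function of a free convolution power, so it extends to an analytic self-map of the upper half-plane [BB]. Hence
$$\frac1{\omega(z)}=\int\frac{\mu_V(ds)}{z-s}$$
for a positive measure $\mu_V$. Its support lies in an interval $[-C,C]$, where $C\ge C_0$ depends only on $C_0$ and $\alpha$.

To the right of the support of $V$, the function $1/g_V$ is increasing and concave, being a harmonic mean of affine functions. So there $\zeta_V$ is convex and $\zeta_V'\le1$. Suppose that $w>0$ lies in this region and $\zeta_V'(w)>0$. Then $\omega$ continues analytically along $(\zeta_V(w),\infty)$ with positive values. By Stieltjes inversion,
$$\operatorname{supp}\mu_V\subset(-\infty,\zeta_V(w)],\qquad\omega(\zeta_V(w)+s)\ge w+s\quad(s>0).\tag{7}$$

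**Lemma 5.2.** *Fix $j$ and let $V_i$ be independent copies of $V$. Let $\mu_j$ be the spectral measure of $\sum_{i\ne j}V_ix_ix_i^*$ at the vector $x_j$. For $N\ge N_0$, with probability at least $1-N^{-2}$,*
$$\Big|\int s^m\,(\mu_j-\mu_V)(ds)\Big|\le N^{-c/2}\quad\text{for all integers }0\le m\le(\log\log N)^2 .$$
*Here $N_0$ depends on the law of $V$ only through $C_0$.*

*Step 2: the lower bound.* Take $V=\delta$, a Bernoulli variable with mean $\beta$, and let $\zeta$ denote $\zeta_\delta$ with $\alpha$ in place of $\alpha_N$. With $y=w-1+\beta$,
$$\zeta(w)=\alpha y+\frac{(1-\alpha)\beta(1-\beta)}y+\alpha+\beta-2\alpha\beta .$$
Its minimum over $y>0$ is $\rho_+$. Since $\alpha+\beta<1$, this minimum is attained at a point $w_*>1$.

By (7), the corresponding $\omega$ inverts $\zeta$ on $(\rho_+,\infty)$, and $\omega(z)\to w_*$ as $z\downarrow\rho_+$. Since $\zeta'(w_*)=0$, the function $\omega$ is not analytic at $\rho_+$. So $\rho_+$ lies in the support of the limit of the measures $\mu_\delta$. Lemma 5.2 now gives $\lambda_{\max}(\Pi_J)\ge\rho_+-o(1)$ in probability.

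*Step 3: estimates along a random order.* Fix $w_0>w_*$ and $\varepsilon>0$. Put
$$w=1/g_\delta(w_0)>0,\qquad h=w_0-w>0,\qquad b=\alpha_Nw+2\varepsilon .$$
Then $b+h=\zeta_\delta(w_0)+2\varepsilon$.

For $\tau\in[0,1]$, let $V^\tau$ be distributed as $\delta-h$ with probability $\tau$, and let it be zero otherwise. Then $g_{V^\tau}(w)=1/w$, and hence $\zeta_{V^\tau}(w)=\alpha_Nw$. The derivative
$$\zeta_{V^\tau}'(w)=1-(1-\alpha_N)w^2\,\mathbb E(w-V^\tau)^{-2}$$
is affine in $\tau$. It equals $\alpha_N$ at $\tau=0$, and it equals $\zeta'_\delta(w_0)$ at $\tau=1$, which is positive for large $N$. By (7), for every $\tau$,
$$\operatorname{supp}\mu_{V^\tau}\subset[-C,b-2\varepsilon],\qquad\int\frac{\mu_{V^\tau}(ds)}{b-s}\le\frac1{w+2\varepsilon}.$$

Give the indices independent uniform times $\tau_j\in[0,1]$. Let $\mu_j$ now be the spectral measure at $x_j$ of
$$K_j=\sum_{i:\,\tau_i<\tau_j}(\delta_i-h)x_ix_i^* .$$
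Conditionally on $\tau_j$, Lemma 5.2 applies with $V=V^{\tau_j}$. First test $\mu_j$ against $((s+C)/(b-\varepsilon+C))^m$, where $m=\lfloor(\log\log N)^2\rfloor$. Then test it against fixed polynomials approximating $1/\max(b-s,\varepsilon)$. We find that, with probability at least $1-1/N$, for all $j$,
$$\mu_j\big((b-\varepsilon,\infty)\big)\le\log^{-5}N,\qquad\int_{s\le b-\varepsilon}\frac{\mu_j(ds)}{b-s}\le\frac1{w+3\varepsilon/2}.\tag{8}$$

*Step 4: the barrier.* Condition on the times and reveal the $\delta_j$ in their order. Before $\delta_j$ is revealed, put $R=(b-K_j)^{-1}$. Stop if (8) fails for $j$, or if $0\prec R\preceq\log^2N$ fails. Both conditions are predictable. While they hold, for large $N$,
$$a:=x_j^*Rx_j\le\frac1{w+\varepsilon},\qquad|Rx_j|^2\le\varepsilon^{-2}+1 .$$

Revealing $\delta_j$ adds to $R$ the matrix
$$Y=\phi(\delta_j-h,a)\,Rx_jx_j^*R,\qquad\phi(v,a)=\frac v{1-va}.$$
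Since $w>1-h$, the denominator is bounded below by a positive constant. Hence positive definiteness is preserved and $\phi$ is bounded.

The function $a\mapsto\mathbb E\phi(\delta-h,a)$ is strictly increasing and vanishes at $a=1/w$. So at our value of $a$ it is bounded above by a negative constant. Consequently there is a constant $B$ such that
$$Y\preceq B,\qquad\mathbb EY+B^{-1}\mathbb EY^2\preceq0,$$
with expectations over $\delta_j$.

By Lemma 5.1, with probability at least $1-1/N$, we have $R\preceq1/b+2B\log N<\log^2N$ throughout. So, with probability at least $1-2/N$, the process never stops. At its end, $b+h-\sum_j\delta_jx_jx_j^*\succ0$. Let $w_0\downarrow w_*$ and $\varepsilon\downarrow0$. Q.e.d.

**Proof of Corollary 3.2.** Let $D$ be the diagonal matrix that selects the rows, and put $\Pi=U^*DU$. Then
$$\Pi_{jl}-\alpha1_{j=l}=\sum_k(D_{kk}-\alpha)\overline{U_{kj}}U_{kl},\qquad\sum_k|U_{kj}U_{kl}|^2\le N^{-2c}.$$
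By Hoeffding's inequality, (B) holds with exponent $c/2$ with probability tending to one. The squared norm of the submatrix is $\lambda_{\max}(\Pi_J)$. Condition on $D$ and apply Theorem 3.1. Q.e.d.

**Proof of Theorem 4.1.** Choose an admissible $M$ that attains $\Lambda(Z)$ within $\varepsilon$. Put
$$M_1=(M^{-1}+\varepsilon)^{-1},\qquad\tau=\frac{\varepsilon^3}{16},\qquad\kappa=\frac{\varepsilon^5}t,\qquad K=\frac4{\kappa\varepsilon},$$
$$\Delta=\mathbb E\Phi_Z(M_1)+\varepsilon\,\mathbb EZ^2 .$$
Then $M_1\preceq1/\varepsilon$ and $M_1^{-1}-Z\succeq\varepsilon$. Since $M_1\preceq M$,
$$n\Delta\preceq n\mathbb E\Phi_Z(M)+\varepsilon.\tag{9}$$
Also $\|\Delta\|\le\theta/\sqrt n+2/(\varepsilon n)\le3\theta^2/\varepsilon$.

**Lemma 5.3.** *If $R\succ0$ and $(R-M_1)_F\preceq\tau$, then $R^{-1}\succ Z$ and*
$$\Phi_Z(R)=Z+Z\,\Xi\,Z\ \text{ with }\ 0\preceq\Xi\preceq2/\varepsilon,\qquad\Phi_Z(R)\preceq\Phi_Z(M_1)+\tfrac\varepsilon2Z^2 .$$

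*Step 1: the capped resolvent.* Start from $R_0=M_1$. Given $0\prec R_{k-1}\preceq1/\kappa$, put
$$Q_k=(R_{k-1}^{-1}+\Delta)^{-1}.$$
The condition on $\theta$ gives $\|\Delta\|\le\kappa/2$. Therefore
$$0\prec Q_k\preceq2/\kappa,\qquad\|Q_k-R_{k-1}\|\le2\|\Delta\|/\kappa^2\le\tau/2.\tag{10}$$
Moreover,
$$R_{k-1}-Q_k=Q_k\Delta Q_k+Q_k\Delta R_{k-1}\Delta Q_k\succeq Q_k\Delta Q_k .$$

Let $F_k$ be the range of $Z_k$. Say that step $k$ *succeeds* if $(Q_k-M_1)_{F_k}\preceq\tau$. In that case set $\Phi_k=\Phi_{Z_k}(Q_k)$ and
$$R_k'=(Q_k^{-1}-Z_k)^{-1}=Q_k+Q_k\Phi_kQ_k\succ0 .$$
Then define, by functional calculus,
$$R_k=\min(R_k',1/\kappa),\qquad D_k=R_k'-R_k\succeq0 .$$
For $s\ge1/\kappa$ we have $\kappa-1/s\le\kappa^2(s-1/\kappa)$. Hence $R_k^{-1}\preceq(R_k')^{-1}+\kappa^2D_k$.

If step $k$ fails, set $\Phi_k=Z_k$ and stop. All increments considered below are zero at steps that are not reached. By Lemma 5.3, in either case $\Phi_k=Z_k+Z_k\Xi_kZ_k$ with $0\preceq\Xi_k\preceq2/\varepsilon$, and
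$$\mathbb E_{k-1}\Phi_k\preceq\Delta-\tfrac\varepsilon2\,\mathbb EZ^2.\tag{11}$$

If the first $m$ steps succeed, summation gives two inequalities:
$$R_m+\sum_{k\le m}D_k\preceq M_1+\sum_{k\le m}Q_k(\Phi_k-\Delta)Q_k,\tag{12}$$
$$0\prec R_m^{-1}\preceq M_1^{-1}+m\Delta-\sum_{k\le m}Z_k+\kappa^2\sum_{k\le m}D_k.\tag{13}$$
It remains to show that all steps succeed and that $\kappa^2\sum_kD_k$ is small.

*Step 2: failure is unlikely.* Fix $j$ and condition on $Z_j$. This does not affect the law of the earlier steps. Let the columns of $U$ form an orthonormal basis of $F_j$. Let $T$ be the first $k\le j$ at which $Q_k$ is defined and $U^*(Q_k-M_1)U\preceq\tau$ is false, with $T=\infty$ if there is none. Put
$$Y_k=1(k<\min(j,T))\,U^*Q_k\Phi_kQ_kU .$$

For $k<T$ we have $U^*Q_kU\preceq2/\varepsilon$. By (10), the columns $w_a$ of $Q_kU$ then satisfy $|w_a|^2\le K$. These columns are predictable, and
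$$|w_a^*\Phi_kw_b|\le|w_a^*Z_kw_b|+\frac2\varepsilon|Z_kw_a|\,|Z_kw_b|.$$
Let $B=5rK\theta/\varepsilon$. By (A2) and (2),
$$\sum_k\mathbb E_{k-1}\|Y_k\|^2\le18r^2K^2\theta^2/\varepsilon^2\le B^2 .$$
Outside an event of probability $r\chi/n$, we have $|Z_kw_a|\le\theta|w_a|$ for all $k$ and $a$. In that case $\|Y_k\|\le2rK\theta\le B$.

Apply Lemma 5.1, and then (11) and (12). Outside an event of probability $r\chi/n+re^{-t}$, for every $m<\min(j,T)$ such that the first $m$ steps succeed,
$$U^*(R_m-M_1)U\preceq\sum_{k\le m}(Y_k-\mathbb E_{k-1}Y_k)\preceq2tB=\frac{40r\theta t^2}{\varepsilon^7}\le\frac\tau2 .$$
Taking $m=T-1$ and using (10), we see that $T\le j$ is then impossible. So step $j$ does not fail. Summing over $j$,
$$\mathbb P(\text{some step fails})\le q:=r(\chi+ne^{-t}).$$

*Step 3: the total correction is small.* Now put
$$Y_k=1(\text{step }k\text{ succeeds})\,Q_k\Phi_kQ_k .$$
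On success, the projection $P$ onto $F_k$ satisfies $\|Q_kP\|^2\le\|Q_k\|\,\|PQ_kP\|\le K$. Also $\Phi_k=P\Phi_kP$ and $\Phi_k^2\preceq9\varepsilon^{-2}Z_k^2$. Therefore
$$\|Y_k\|\le3K/\varepsilon,\qquad Y_k^2\preceq9K\varepsilon^{-2}Q_kZ_k^2Q_k .$$

Let $f_k$ be the conditional probability, given the past, that step $k$ is reached and fails. Take $B=18K/\varepsilon^3$. By (10) and (11), the variance is absorbed by the negative drift:
$$\mathbb E_{k-1}Y_k+B^{-1}\mathbb E_{k-1}Y_k^2\preceq Q_k\Delta Q_k+4\kappa^{-2}f_k .$$
Since $\mathbb E\sum_kf_k\le q$, we have $\sum_kf_k\le\varepsilon$ outside an event of probability $q/\varepsilon$.

We combine this with Lemma 5.1 and (12). With probability at least $1-pe^{-t}-2q/\varepsilon$, all steps succeed and
$$\kappa^2\sum_kD_k\preceq\frac{\kappa^2}\varepsilon+\kappa^2tB+4\varepsilon\le\varepsilon+72\varepsilon+4\varepsilon .$$
Then (13) and (9) give
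$$S\prec A+M^{-1}+n\mathbb E\Phi_Z(M)+79\varepsilon\preceq\Lambda(Z)+80\varepsilon .$$
Q.e.d.

## Appendix

**Proof of Lemma 5.1.** Let $Y_k'=\min(Y_k,B)$. The scalar inequality $e^{\min(s,1)}\le1+s+s^2$ gives
$$\log\mathbb E_{k-1}e^{Y_k'/B}\preceq W_k:=B^{-1}\mathbb E_{k-1}Y_k+B^{-2}\mathbb E_{k-1}Y_k^2 .$$
By Lieb's concavity theorem, as in [Tr2], the process $\operatorname{tr}\exp\sum_{k\le m}(Y_k'/B-W_k)$ is a nonnegative supermartingale starting from $d$. It therefore stays below $e^t$ with probability at least $1-de^{-t}$. Q.e.d.

**Proof of Lemma 5.2.** Put $\vartheta=N^{-c}$ and $L=\log^2N$, and fix $z$ with $|z|=L$. Let
$$g=g_V(\omega(z)),\qquad\sigma=\omega(z)-1/g .$$
Then $\sigma=O(1)$, and $\zeta_V(\omega(z))=z$ gives $g=\alpha_N/(z-\sigma)$. With $\phi(v,a)=v/(1-va)$ as before,
$$\mathbb E\phi(V-\sigma,g)=g^{-1}\Big(\mathbb E\frac{\omega(z)-\sigma}{\omega(z)-V}-1\Big)=0 .$$

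Reveal the indices other than $j$ in a uniformly random order $i_1,\dots,i_{N-1}$, together with their values $V_{i_k}$. Put
$$Q_k=\Big(z-\sigma-\sum_{m\le k}(V_{i_m}-\sigma)x_{i_m}x_{i_m}^*\Big)^{-1}.$$
Then $\|Q_k\|\le2/L$. For indices $a,l$ not yet revealed, let
$$e_k(a,l)=x_a^*Q_kx_l-g1_{a=l}.$$
By (B), $|e_0(a,l)|\le2\vartheta/L$. If $i=i_k\notin\{a,l\}$, the Sherman–Morrison formula gives
$$e_k(a,l)-e_{k-1}(a,l)=\phi\big(V_i-\sigma,\ g+e_{k-1}(i,i)\big)\,e_{k-1}(a,i)\,e_{k-1}(i,l).$$

Stop when one of these errors first exceeds $\vartheta$ in modulus. For a fixed pair $(a,l)$, set the increments to zero from the step at which $a$ or $l$ is chosen. Until we stop, the factor $\phi$ is bounded and its mean over $V_i$ is $O(\vartheta)$. Since $\sum_ix_ix_i^*=I$ and $i_k$ is uniform among $N-k$ indices,
$$\mathbb E_{k-1}|x_a^*Q_{k-1}x_{i_k}|^2\le\frac4{L^2(N-k)},$$
and the same bound holds for $x_{i_k}^*Q_{k-1}x_l$.

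Thus the increments are $O(\vartheta^2)$. Their conditional means sum to $O(\vartheta/\log^3N)$, and their conditional second moments sum to $O(\vartheta^2/\log^3N)$. Apply Lemma 5.1 to the real and imaginary parts and their negatives, with $B=\vartheta/\log^2N$ and $t=10\log N$. With probability $1-O(N^{-8})$, all errors remain $O(\vartheta/\log N)$, so we never stop.

In particular, $a_*:=x_j^*Q_{N-1}x_j=g+O(\vartheta)$. We have
$$Q_{N-1}^{-1}=z-\sum_{i\ne j}V_ix_ix_i^*-\sigma x_jx_j^*,$$
so the Sherman–Morrison formula gives
$$\int\frac{\mu_j(ds)}{z-s}=\frac{a_*}{1+\sigma a_*}=\frac1{\omega(z)}+O(\vartheta).$$

A union bound over $N$ equally spaced points, together with Lipschitz continuity, extends this to the whole circle $|z|=L$. By Cauchy's formula, the $m$-th moments of $\mu_j$ and $\mu_V$ differ by $O(\vartheta L^{m+1})$. This is $N^{-c+o(1)}$ for $m\le(\log\log N)^2$. Q.e.d.

**Proof of Lemma 5.3.** Let $M_2=M_1+\tau$. The function $f(s)=s/(1+\tau s)$ is operator monotone on $(-1/\tau,\infty)$, and $f(s)\ge s-8\tau$ on $[-1,2]$. Hence
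$$M_2^{-1}=f(M_1^{-1})\succeq f(Z+\varepsilon)\succeq Z+\varepsilon/2 .$$
So the matrices $\Xi_i=(M_i^{-1}-Z)^{-1}$ satisfy $0\preceq\Xi_1\preceq1/\varepsilon$ and $0\preceq\Xi_2\preceq2/\varepsilon$.

Since $R_F\preceq(M_2)_F$, formula (3) shows that $R^{-1}\succ Z$ and $[(R^{-1}-Z)^{-1}]_F\preceq(\Xi_2)_F$. This gives the required representation of $\Phi_Z(R)$, and also $\Phi_Z(R)\preceq\Phi_Z(M_2)$. Finally,
$$\Phi_Z(M_2)-\Phi_Z(M_1)=\tau\,\Phi_Z(M_2)\Phi_Z(M_1)=\tau Z(I+\Xi_2Z)(I+Z\Xi_1)Z\preceq\frac{6\tau}{\varepsilon^2}Z^2\preceq\frac\varepsilon2Z^2 .$$
Q.e.d.

## References

[AZ] P. Abdalla, N. Zhivotovskiy. Covariance estimation: optimal dimension-free guarantees for adversarial corruption and heavy tails. *J. Eur. Math. Soc.*

[AHH] A. Ambainis, A. Harrow, M. Hastings. Random tensor theory: extending random matrix theory to mixtures of random product states. *Comm. Math. Phys.* 310 (2012).

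[BY] Z. Bai, Y. Yin. Limit of the smallest eigenvalue of a large dimensional sample covariance matrix. *Ann. Probab.* 21 (1993).

[BBH] A. Bandeira, M. Boedihardjo, R. van Handel. Matrix concentration inequalities and free probability. *Invent. Math.* 234 (2023).

[BSS] J. Batson, D. Spielman, N. Srivastava. Twice-Ramanujan sparsifiers. *SIAM J. Comput.* 41 (2012).

[BB] S. Belinschi, H. Bercovici. Atoms and regularity for measures in a partially defined free convolution semigroup. *Math. Z.* 248 (2004).

[BH] T. Brailovskaya, R. van Handel. Universality and sharp matrix concentration inequalities. *Geom. Funct. Anal.* 34 (2024).

[CT] D. Chafaï, K. Tikhomirov. On the convergence of the extremal eigenvalues of empirical covariance matrices with dependence. *Probab. Theory Related Fields* 170 (2018).

[CL] G. Chen, X. Lyu. Tracy–Widom law for sample covariance matrices under quadratic form concentration. arXiv:2610.41416.

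[FMPW] Z. Fan, R. Ma, E. Paquette, Z. Wang. Anisotropic local law for non-separable sample covariance matrices. arXiv:2602.17960.

[F] B. Farrell. Limiting empirical singular value distribution of restrictions of discrete Fourier transform matrices. *J. Fourier Anal. Appl.* 17 (2011).

[HZG] M. Haikin, R. Zamir, M. Gavish. Random subsets of structured deterministic frames have MANOVA spectra. *Proc. Natl. Acad. Sci. USA* 114 (2017).

[K] D. Kunisky. Generic MANOVA limit theorems for products of projections. arXiv preprint, 2023.

[L] F. Lehner. Computing norms of free operators with matrix coefficients. *Amer. J. Math.* 121 (1999).

[MM] R. Ma, T. Misiakiewicz. The anisotropic local law for sample covariance matrices under quadratic-form concentration. arXiv:2609.09440.

[SW] P. von Soosten, S. Warzel. Random characteristics for Wigner matrices. *Electron. Commun. Probab.* 24 (2019).

[SV] N. Srivastava, R. Vershynin. Covariance estimation for distributions with $2+\varepsilon$ moments. *Ann. Probab.* 41 (2013).

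[Ti] K. Tikhomirov. Sample covariance matrices of heavy-tailed distributions. *Int. Math. Res. Not.* (2018).

[Tr1] J. Tropp. On the linear independence of spikes and sines. *J. Fourier Anal. Appl.* 14 (2008).

[Tr2] J. Tropp. Freedman's inequality for matrix martingales. *Electron. Commun. Probab.* 16 (2011).

[Y] P. Yaskov. The universality principle for spectral distributions of sample covariance matrices. arXiv preprint, 2014.

[YBK] Y. Yin, Z. Bai, P. Krishnaiah. On the limit of the largest eigenvalue of the large dimensional sample covariance matrix. *Probab. Theory Related Fields* 78 (1988).
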